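\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,geometry,hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sph}{\mathbb S}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\Dir}{\mathrm D}
\newcommand{\Neu}{\mathrm N}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\1}{\mathbf 1}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Div}{div}

\title{Exact optimality of the ball for Riesz means\\ of the Laplacian on convex domains}
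\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that, among convex sets of given volume, the ball is the unique maximizer of the Dirichlet Riesz mean of any order $\gamma>2$, and the unique minimizer of the Neumann Riesz mean, at every sufficiently large energy. Earlier results give only the convergence of the optimizers to a ball. The Dirichlet statement is false for every $\gamma<2$. We give two applications: a Faber--Krahn inequality for Riesz means of large order that holds at all energies, and a Neumann analogue of Luttinger's heat trace inequality for convex sets and short times.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper asks whether the ball is an exact, and not only an asymptotic, solution of the shape optimization problem for Riesz means of Laplace eigenvalues. We answer this for convex sets and exponents above $2$. To do so, we compare the boundary layer of a domain with that of a half-space at the level of the second shape derivative.

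Let $n\ge2$. Throughout, a convex set $\Omega\subset\R^n$ is bounded, open and non-empty, and $\Omega^*$ is a ball of the same volume. For $\sharp\in\{\Dir,\Neu\}$, let $H^\sharp_\Omega$ be the Dirichlet or Neumann Laplacian, with eigenvalues $\lambda_j^\sharp(\Omega)$. The Riesz mean of order $\gamma$ is
\[
R_\gamma^\sharp(\Omega,\lambda)=\sum_{j:\,\lambda_j^\sharp(\Omega)<\lambda}\big(\lambda-\lambda_j^\sharp(\Omega)\big)^\gamma .
\]
For $\gamma\ge1$, the Weyl term bounds $R^\Dir_\gamma$ from above and $R^\Neu_\gamma$ from below. These are the inequalities of Berezin--Li--Yau and Kr\"oger, see \cite{FLW}. Their best possible form in terms of the volume is obtained by maximizing $R_\gamma^\Dir(\cdot,\lambda)$ and minimizing $R_\gamma^\Neu(\cdot,\lambda)$ at fixed volume.

For the Dirichlet heat trace, the corresponding problem was solved by Luttinger \cite{Lut}: for every open set of finite measure,
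\begin{equation}\label{eq:Lut}
\Tr e^{-tH^\Dir_\Omega}\le\Tr e^{-tH^\Dir_{\Omega^*}},\qquad t>0 .
\end{equation}
His proof rearranges a path integral and has no counterpart for Riesz means. For these, Larson \cite{Lar} and Frank and Larson \cite{FL20,FLconvex} proved that the optimal convex sets converge to a ball as $\lambda\to\infty$; see also \cite{FL26}. Whether they are \emph{equal} to a ball for large $\lambda$ is left open by these works. To our knowledge, it was not known for any $\gamma$.

Let $\A(\Omega)=\inf_x|\Omega\,\triangle\,(x+\Omega^*)|/|\Omega|$ be the Fraenkel asymmetry. Our main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and $\gamma>2$. There are $\Lambda,c>0$, depending only on $n$ and $\gamma$, such that for every convex $\Omega\subset\R^n$ and every $\lambda\ge\Lambda|\Omega|^{-2/n}$,
\begin{align*}
R^\Dir_\gamma(\Omega,\lambda)&\le R^\Dir_\gamma(\Omega^*,\lambda)-c\,\lambda^{\gamma+\frac{n-1}2}|\Omega|^{\frac{n-1}n}\A(\Omega)^2,\\
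R^\Neu_\gamma(\Omega,\lambda)&\ge R^\Neu_\gamma(\Omega^*,\lambda)+c\,\lambda^{\gamma+\frac{n-1}2}|\Omega|^{\frac{n-1}n}\A(\Omega)^2 .
\end{align*}
In particular, the ball is the unique optimizer in both problems.
\end{theorem}

In the Dirichlet case the threshold $2$ is the correct one.

\begin{proposition}\label{prop:sharp}
Let $0\le\gamma<2$, and let $\lambda$ be a Dirichlet eigenvalue of the unit ball $B$ with a non-radial eigenfunction. Then there are smooth convex sets $\Omega$, arbitrarily close to $B$, with $|\Omega|=|B|$ and $R_\gamma^\Dir(\Omega,\lambda)>R_\gamma^\Dir(B,\lambda)$.
\end{proposition}

We comment on these statements and on related work.

\begin{remark}
Theorem \ref{thm:main} does not follow from an asymptotic expansion with an error term. The two-term formula of \cite{FL25}, for instance, cannot distinguish the ball from a set whose excess perimeter is smaller than the error. Every error in our proof therefore has to vanish quadratically at the ball, uniformly in $\lambda$.
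\end{remark}

\begin{remark}
Passing from convergence to equality through the second variation is an idea of Fuglede \cite{Fug}. It was carried out for nonlocal perimeters in \cite{FFMMM} and for spectral functionals of convex sets by Prunier \cite{Pru}. Sharp stability of finitely many Dirichlet eigenvalues near the ball is proved in \cite{BLNP}, with constants that grow with the index. Eigenvalue sums near the ball, which correspond to $\gamma=1$, are studied by Baur \cite{Baur}. Proposition \ref{prop:sharp} rests on the classical splitting of multiple eigenvalues, used for single eigenvalues in \cite{Ber}.
\end{remark}

\begin{remark}
We do not decide the endpoint $\gamma=2$, and we make no claim about the optimal threshold in the Neumann case. Convexity is used in an essential way. Our thresholds come from compactness arguments and are not explicit.
\end{remark}

Parts of the proof resemble Kersten's analysis \cite{Ker} of heat traces with a weight that is singular at the boundary, which in turn builds on Brown \cite{Bro}. There, the domain is divided according to the distance to the boundary, and the main term comes from a comparison with a half-space. Our starting point is that the derivatives of a spectral trace along a deformation of the domain are controlled by weighted traces. The weight is the squared gradient of the deformation. With $h=\lambda^{-1/2}$, three regions arise:
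\begin{itemize}
\item The bulk does not feel the boundary. It reproduces the variation of the volume term exactly.
\item The layer at distance of order $h$ is compared with a half-space. This gives an explicit quadratic form with a definite sign.
\item At distances much smaller than $h$ the weight may concentrate. Where \cite{Ker} uses a Hardy inequality, we use a gradient bound that follows from convexity.
\end{itemize}
A Riesz mean is not local on the scale $h$, so we cut it into pieces that are local on the scales $2^jh$. The $j$-th piece contributes at most a multiple of $(j+1)2^{-j(\gamma-2)}$ to the second variation. This is where $\gamma>2$ enters.

We now turn to two applications. For large exponents, the restriction on $\lambda$ can be removed.

\begin{theorem}\label{thm:all}
For each $n\ge2$ there is $\gamma_n<\infty$ such that, for all $\gamma\ge\gamma_n$, all convex $\Omega\subset\R^n$ and all $\lambda>0$,
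\[
R_\gamma^\Dir(\Omega,\lambda)\le R_\gamma^\Dir(\Omega^*,\lambda).
\]
The inequality is strict unless $\Omega$ is a ball or $\lambda\le\lambda_1^\Dir(\Omega^*)$.
\end{theorem}

For convex sets this strengthens \eqref{eq:Lut}, which is recovered by a Laplace transform in $\lambda$. The second application concerns the Neumann analogue of \eqref{eq:Lut}, for which no rearrangement argument is available.

\begin{corollary}\label{cor:heat}
There are $t_0,c>0$, depending only on $n$, such that for every convex $\Omega\subset\R^n$ and $0<t\le t_0|\Omega|^{2/n}$,
\[
\Tr e^{-tH^\Neu_\Omega}\ge\Tr e^{-tH^\Neu_{\Omega^*}}+c\,t^{-\frac{n-1}2}|\Omega|^{\frac{n-1}n}\A(\Omega)^2 .
\]
\end{corollary}

\subsection{Notation}
We treat both boundary conditions at once and mostly omit $\sharp$. We put $\varsigma=-1$ in the Dirichlet case and $\varsigma=1$ in the Neumann case. Always $0<h\le1$. Constants $C,c>0$ depend only on $n$ and on the data fixed in the statement at hand, and never on $h$ or on the domain. For a function $G$ on $[0,\infty)$ we write
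\[
Z_{G,h}(\Omega)=h^{n-1}\Tr G(h^2H_\Omega)-h^{-1}L_G|\Omega|,\qquad L_G=(2\pi)^{-n}\int_{\R^n}G(|\xi|^2)\,d\xi .
\]
Let $B$ be the unit ball, $\Sph=\partial B$, $d(x)=1-|x|$ and $T_r=\{x\in B: d(x)<r\}$. For $u$ on $\Sph$, $\|u\|$ is the $L^2$ norm, $\|u\|_\Lip=\|u\|_\infty+\|\nabla u\|_\infty$, and $u_\ell$ is the component in the spherical harmonics of degree $\ell$. The natural norm for our problem is
\[
[u]_h^2=\sum_{\ell\ge0}m_h(\ell)\|u_\ell\|^2,\qquad m_h(\ell)=\frac{(1+\ell)^2}{1+h\ell}\ge1 .
\]
Finally, $P_\ell(\cos\vartheta)$ is the zonal harmonic of degree $\ell$ on $\Sph$, normalized by $P_\ell(1)=1$.

\subsection{Structure of the paper}
Section \ref{sec:geom} transfers the problem to the ball and computes the variations of the trace. Section \ref{sec:main} studies the quadratic form of the half-space. Section \ref{sec:heat} contains the heat kernel estimates. In Section \ref{sec:regions} we estimate the variations region by region and find the asymptotics of the second variation at the ball. The results stated above are proved in Section \ref{sec:proofs}.

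\section{Geometric constructions for nearly spherical convex sets}\label{sec:geom}

\subsection{Deformations of the ball}
For a Lipschitz function $u\colon\Sph\to(-1,1)$, let
\[
\Omega_u=\{r\theta:\ \theta\in\Sph,\ 0\le r<1/(1+u(\theta))\}.
\]
This set is convex exactly when its gauge $|x|(1+u(x/|x|))$ is a convex function.

\begin{definition}
We call $u$ \emph{admissible} if $\Omega_u$ is convex and $\|u\|_\Lip\le\varepsilon_0$, where $\varepsilon_0=\varepsilon_0(n)$ is a small constant fixed below. We call $u$ \emph{normalized} if $|\Omega_u|=|B|$ and $\Omega_u$ has its barycenter at $0$.
\end{definition}

The gauge depends affinely on $u$. Hence, if $u$ is admissible, so are $su$ for $s\in[0,1]$ and all averages of rotations of $u$. Small multiples of any smooth function are admissible.

\begin{lemma}\label{lem:graph}
If convex sets of volume $|B|$ converge to a ball in the Hausdorff distance, then they are eventually translates of sets $\Omega_{u^k}$ with $u^k$ normalized and $\|u^k\|_\Lip\to0$. If $u$ is admissible and normalized, then $\A(\Omega_u)\le C\|u\|$ and
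\begin{equation}\label{eq:constraint}
\Big|\int_\Sph u-\frac{n+1}2\|u\|^2\Big|\le C\|u\|_\infty\|u\|^2,\qquad \|u_0\|+\|u_1\|\le C\|u\|^2 .
\end{equation}
\end{lemma}

\begin{proof}
After centering, $\delta=\|u^k\|_\infty\to0$. Let $\mathsf g$ be the gauge, $\theta\in\Sph$ a point where it is differentiable, and $e$ a unit vector. For $0<t<1/2$, convexity gives
\[
t\,\nabla\mathsf g(\theta)\cdot e\le\mathsf g(\theta+te)-\mathsf g(\theta)\le t\,\theta\cdot e+C(t^2+\delta).
\]
With $t=\sqrt\delta$ we get $\|\nabla u^k\|_\infty\le C\sqrt\delta$. The bound on $\A$ is immediate. For \eqref{eq:constraint}, expand $\int_\Sph(1+u)^{-n}=|\Sph|$ and $\int_\Sph\theta(1+u)^{-n-1}=0$ in powers of $u$.
\end{proof}

Fix a smooth $\chi\colon[0,1]\to[0,1]$ that vanishes on $[0,1/2]$ and has $\chi(1)=1$. We extend $u$ to $B$ and define a weight by
\[
U(r\theta)=\chi(r)\big(e^{(1-r)^2\Delta_\Sph}u\big)(\theta),\qquad w=|U|+|\nabla U| .
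\]

\begin{lemma}\label{lem:ext}
We have $\|w\|_\infty\le C\|u\|_\Lip$, and $\int_{T_r}w^2\le Cr[u]_h^2$ for all $r\ge h$.
\end{lemma}

\begin{proof}
The heat semigroup on $\Sph$ does not increase $\|\cdot\|_\Lip$. The kernel of $t^2\Delta_\Sph e^{t^2\Delta_\Sph}$ has integral zero and obeys a Gaussian bound on the scale $t$. Hence $\|\partial_te^{t^2\Delta_\Sph}u\|_\infty\le C\|\nabla u\|_\infty$, which proves the first claim. The integral of $w^2$ over the sphere $\{d=t\}$ is at most $C\sum_\ell(1+\ell)^2e^{-t^2\ell^2}\|u_\ell\|^2$. Integrate over $0<t<r$ and use $\min(r,1/\ell)\le2r/(1+h\ell)$.
\end{proof}

For $s\in[0,1]$, the map $\Psi_s(x)=x/(1+sU(x))$ takes $B$ onto $\Omega_{su}$. Put
\[
J_s=\det D\Psi_s,\qquad A_s=J_s(D\Psi_s^TD\Psi_s)^{-1},\qquad c_s=(A_s,J_s).
\]
We fix $\varepsilon_0$ so small that $\Psi_s$ is bi-Lipschitz with constant $2$ and that $c_s$ lies in the set
\[
\mathcal U=\{(A,J)\in L^\infty(B):\ A=A^T,\ \|A-I\|_\infty<1/2,\ \|J-1\|_\infty<1/2\}.
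\]
Since $c_s(x)$ is a smooth function of $(x,sU(x),s\nabla U(x))$, we have
\begin{equation}\label{eq:cs}
|\partial_s^kc_s|\le Cw^k,\qquad k=1,2,3 .
\end{equation}

\subsection{Variations of the trace}
Let $V$ be the real space $H_0^1(B)$ or $H^1(B)$. For $c=(A,J)$ define the forms
\[
\fa_c(v,v')=\int_B\big(h^2A\nabla v\cdot\nabla v'+Jvv'\big),\qquad\fm_c(v,v')=\int_BJvv' ,
\]
which are linear in $c$. For $c\in\mathcal U$, let $\omega_j^2\ge1$ be the eigenvalues of $\fa_c$ relative to $\fm_c$, with $\fm_c$-orthonormal eigenfunctions $v_j$. For $c=c_s$ we have $\omega_j^2=1+h^2\lambda_j(\Omega_{su})$. We identify a function $g(\omega)$ with $G(E)=g(\sqrt{1+E})$, $E\ge0$, and set
\[
\Phi(c)=\sum_jg(\omega_j),\qquad\text{so that}\qquad\Phi(c_s)=\Tr G(h^2H_{\Omega_{su}}).
\]

Fix $c$ and give $V$ the inner product $\fa_c$. Let $K$, $\alpha$, $\mu$ be the self-adjoint operators on $V$ that represent $\fm_c$, $\fa_b$, $\fm_b$, where $b\in L^\infty$ is a perturbation of $c$. The operator $K$ has eigenvalues $x_j=\omega_j^{-2}$ and orthonormal eigenvectors $e_j=v_j/\omega_j$. Both $K$ and $\mu$ lie in the Schatten class $\mathfrak S_n$. With $\varrho_j=v_j^2+h^2|\nabla v_j|^2$, the Cauchy--Schwarz inequality gives
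\begin{equation}\label{eq:alpha}
\|\alpha\|+\|\mu\|\le C\|b\|_\infty,\qquad\|\alpha e_j\|^2+\|\mu e_j\|^2\le C\int_B|b|^2\varrho_j .
\end{equation}
Moreover, with $F(x)=g(x^{-1/2})$,
\[
\Phi(c+b)=\Tr F(Y),\qquad Y=(1+\alpha)^{-1/2}(K+\mu)(1+\alpha)^{-1/2}.
\]
Let $g$ be a Schwartz function. For every $N$ we can write $F(x)=x^NF_N(x)$ on $[0,1]$ with $F_N\in C_c^\infty(\R)$. Thus
\begin{equation}\label{eq:Duhamel}
\Phi(c+b)=\frac1{2\pi}\int_\R\widehat{F_N}(t)\Tr\big(Y^Ne^{itY}\big)\,dt .
\end{equation}
Since $Y\in\mathfrak S_n$ depends analytically on $b$, Duhamel's formula shows that $\Phi$ is smooth on $\mathcal U$. Its first two derivatives are
\begin{align}
\Phi'(c)[b]&=\sum_j\frac{g'(\omega_j)}{2\omega_j}\big(\fa_b(v_j,v_j)-\omega_j^2\,\fm_b(v_j,v_j)\big),\label{eq:first}\\
\Phi''(c)[b,\tilde b]&=\sum_{j,k}\Big\{F'(z)(z\alpha_{jk}-\mu_{jk})(z\tilde\alpha_{jk}-\tilde\mu_{jk})\Big\}[x_j,x_k].\label{eq:second}
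\end{align}
Here the matrix elements refer to the basis $(e_j)$, and $\{\cdot\}[x_j,x_k]$ is the divided difference in $z$. Indeed, for matrices and polynomial $F$, these formulas follow by differentiating
\[
\frac1{2\pi i}\oint F(z)\,\partial_z\log\det\big(z(1+\alpha)-K-\mu\big)\,dz
\]
in $b$ and integrating by parts in $z$. The general case follows by compressing to the span of $e_1,\dots,e_m$, letting $m\to\infty$, and approximating $F_N$ by polynomials in $C^5$.

For $g(\omega)=\omega^{-2N}$ with $N\ge n+2$ we have $\Phi(c+b)=\Tr Y^N$, and we shall use another form of the second derivative. Put $\Pi=1+(a-1)K$ and $\beta=\alpha+(a-1)\mu$. For matrices, $\Tr Y^N$ is the value of $-(-\partial_a)^N\log\det(\Pi+\beta)/(N-1)!$ at $a=1$. Hence, by the same compression,
\begin{equation}\label{eq:logdet}
\Phi''(c)[b,\tilde b]=\frac1{(N-1)!}\Tr\Big((-\partial_a)^N\big[\Pi^{-1}\beta\,\Pi^{-1}\tilde\beta\big]\Big)\Big|_{a=1}.
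\end{equation}
Every term on the right contains $N$ factors from $\mathfrak S_n$ and is therefore of trace class.

\section{Main contribution to the second variation}\label{sec:main}

\subsection{A class of spectral functions}
Put $M=2n+20$. We say that $g$ is \emph{band-limited of width} $R\ge1$ if it is an even Schwartz function whose Fourier transform is supported in $[-R,R]$. In that case we set
\[
\langle g\rangle_R=R^3\log(2R)\int_\R(1+|\omega|)^M|g(\omega)|\,d\omega .
\]
Such a $g$ is reproduced by convolution with $R\phi(R\,\cdot)$ for a fixed Schwartz function $\phi$. Therefore, for $i\le2$,
\begin{equation}\label{eq:Bernstein}
\sum_{m\in\mathbb Z}\ \sup_{|\omega-m/R|\le2/R}(1+|\omega|)^M|g^{(i)}(\omega)|\le CR^{i+1}\int_\R(1+|\omega|)^M|g|\,d\omega .
\end{equation}

\begin{definition}
$\F$ is the space of functions $G(E)=\sum_jg_j(\sqrt{1+E})$ on $[0,\infty)$, where $g_j$ is band-limited of width $R_j$ and $\sum_j\langle g_j\rangle_{R_j}<\infty$. The infimum of these sums is the norm $\|G\|_\F$.
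\end{definition}

\begin{lemma}\label{lem:class}
\begin{enumerate}
\item[(a)] If $G\in\F$, then $G\in C^2$ and $|G^{(i)}(E)|\le C\|G\|_\F(1+E)^{-n-10}$ for $i\le2$.
\item[(b)] If $G\in C^4$, then $\|G\|_\F\le C\max_{i\le4}\sup_E(1+E)^M|G^{(i)}(E)|$.
\item[(c)] If $\gamma>2$, then $(1-E)_+^\gamma\in\F$.
\item[(d)] The band-limited functions are dense in $\F$. For every $N_0\ge M$, so is the span of the functions $(1+E)^{-N}$ with $N\ge N_0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (a) follows from \eqref{eq:Bernstein}. For (b), extend $G(\omega^2-1)$ from $|\omega|\ge1$ to an even $C^4$ function, and cut it dyadically into compactly supported pieces $g$. The $j$-th Littlewood--Paley block $g_j$ of such a piece has width $2^j$ and satisfies
\[
\int(1+|\omega|)^M|g_j|\le C2^{-4j}\sum_{i\le4}\int(1+|\omega|)^M|g^{(i)}|.
\]
Now sum over $j$ and over the pieces. In (c), the $j$-th block of $(2-\omega^2)_+^\gamma$ is bounded by $C2^{-j\gamma}(1+2^j||\omega|-\sqrt2|)^{-M-2}$. Thus $\langle g_j\rangle_{2^j}\le C(j+1)2^{-j(\gamma-2)}$, which is summable.

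The first claim in (d) holds by definition. For the second, write a band-limited function as $x^{N_0}F_{N_0}(x)$ with $x=(1+E)^{-1}$. Approximate $F_{N_0}$ by polynomials in $C^4[0,1]$ and use (b).
\end{proof}

\subsection{The symbol of the half-space}
For $\xi,\eta\in\R^{n-1}$ and $\vartheta\in[0,\pi]$ write $\eta'=\eta+\xi$, $p=|\eta|^2$, $p'=|\eta'|^2$ and
\[
E_\vartheta=p\cos^2\tfrac\vartheta2+p'\sin^2\tfrac\vartheta2 .
\]
Depending on the boundary condition, let $W$ be one of
\begin{align*}
W^\Dir&=(E_\vartheta-p)(p'-E_\vartheta)=\tfrac14(p'-p)^2\sin^2\vartheta,\\
W^\Neu&=(E_\vartheta-\eta\cdot\eta')^2=\tfrac14\big(|\xi|^2-(p'-p)\cos\vartheta\big)^2 .
\end{align*}
For $G\in\F$ we define
\[
\sigma_G(|\xi|)=-\frac1{\pi(2\pi)^{n-1}}\int_{\R^{n-1}}\int_0^\pi G'(E_\vartheta)\,W\,d\vartheta\,d\eta .
\]
It will turn out that $\varsigma\sigma_G$ is the symbol of the second variation at a flat boundary. The decisive point is that $W\ge0$.

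\begin{lemma}\label{lem:symbol}
We have $|\sigma_G(\tau)|\le C\|G\|_\F\min(\tau^2,\tau)$ for all $\tau>0$. If $G$ is non-increasing and not identically zero, then $\sigma_G(\tau)\ge c_G\min(\tau^2,\tau)$ with $c_G>0$.
\end{lemma}

\begin{proof}
Let $\tau=|\xi|$. For $\tau\le1$ we have $W\le C\tau^2(1+p)$, and $1+E_\vartheta$ is comparable to $1+p$. The upper bound then follows from Lemma \ref{lem:class}(a). For $\tau\ge1$ we may assume $p\le p'$ by symmetry. Then $W\le4E_\vartheta p'\le C\tau^2(1+E_\vartheta)^2$ and $E_\vartheta\ge\max(p,c\tau^2\vartheta^2)$. The integrand is therefore at most $C\|G\|_\F\,\tau^2(1+p)^{-n}(1+\tau^2\vartheta^2)^{-1}$, and its integral is at most $C\|G\|_\F\,\tau$.

Now let $G$ be non-increasing and non-zero. Then $\sigma_G$ is continuous and positive on $(0,\infty)$. By dominated convergence, as $\tau\to0$,
\[
\frac{\sigma_G(\tau)}{\tau^2}\to-\frac1{2(2\pi)^{n-1}}\int_{\R^{n-1}}G'(|\eta|^2)\eta_1^2\,d\eta>0 .
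\]
For $\tau\to\infty$, take $\xi=(\tau,0,\dots,0)$ and substitute $\vartheta=2t/\tau$. Then $E_\vartheta\to p+t^2$, $W^\Dir/\tau^2\to t^2$ and $W^\Neu/\tau^2\to\eta_1^2$. Fatou's lemma gives $\liminf\sigma_G(\tau)/\tau>0$.
\end{proof}

Let $\G_a(x,y)$ be the Green function of $-\Delta+a$ in a ball or a half-space. For boundary points $x\ne y$ put
\begin{equation}\label{eq:K}
\K_a=\begin{cases}(\partial_{\nu_x}\partial_{\nu_y}\G_a)^2&\text{(Dirichlet)},\\[2pt]
|\nabla_x\nabla_y\G_a|^2+a|\nabla_x\G_a|^2+a|\nabla_y\G_a|^2+a^2\G_a^2&\text{(Neumann)}.\end{cases}
\end{equation}
Fix an integer $N\ge N_0$, where $N_0=N_0(n)\ge M$ is large. The value of $(-\partial_a)^N\K_a/(N-1)!$ at $a=1$ depends only on the geodesic distance $r$ from $x$ to $y$ in the boundary. We denote it by $\K^\rho(r)$ for the ball of radius $\rho$, and by $\K^\infty(r)$ for the half-space. Lemma \ref{lem:kernel} below, whose proof is independent of this subsection, shows that $|\K^\infty(r)|\le Cr^{-n}e^{-cr}$.

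\begin{lemma}\label{lem:flat}
For $G(E)=(1+E)^{-N}$ and $\xi\in\R^{n-1}$,
\[
\varsigma\sigma_G(|\xi|)=-\int_{\R^{n-1}}\K^\infty(|z|)\big(1-\cos(\xi\cdot z)\big)\,dz .
\]
\end{lemma}

\begin{proof}
On the boundary of the half-space, $\partial_\nu\partial_\nu\G_a$ in the Dirichlet case is the kernel of the multiplier $-\sqrt{a+|\eta|^2}$. In the Neumann case, $\G_a$ is the kernel of $1/\sqrt{a+|\eta|^2}$. Apply Leibniz's rule to $\partial_a^N\K_a$. In each term one factor is differentiated at least $N/2-1$ times, so it is smooth enough to multiply the other factor as a distribution. Hence $\K^\infty$ agrees, away from the origin, with the distribution whose Fourier transform is
\[
\frac1{(2\pi)^{n-1}}\int_{\R^{n-1}}\frac{(-\partial_a)^N}{(N-1)!}\,\frac{\mathsf q(a)}{\sqrt{(a+p)(a+p')}}\bigg|_{a=1}d\eta .
\]
Here $\mathsf q(a)=(a+p)(a+p')$ in the Dirichlet case and $\mathsf q(a)=(a+\eta\cdot\eta')^2$ in the Neumann case. We have
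\[
\frac1{\sqrt{(a+p)(a+p')}}=\frac1\pi\int_0^\pi\frac{d\vartheta}{a+E_\vartheta},\qquad\mathsf q(-E_\vartheta)=\varsigma W .
\]
So $\mathsf q(a)/(a+E_\vartheta)$ differs from $\varsigma W/(a+E_\vartheta)$ by an affine function of $a$, and the Fourier transform equals $\varsigma\sigma_G$. The two sides of the claimed identity therefore differ by a polynomial. Both sides are even, vanish at $0$ and are $O(|\xi|)$ at infinity, so this polynomial is zero.
\end{proof}

\section{Heat kernel estimates}\label{sec:heat}

\subsection{Bounds for the spectral density}
We use finite speed of propagation in the following form. Let $c\in\mathcal U$ and let $\psi$ be band-limited of width $R$. The kernel $\sum_j\psi(\omega_j)v_j(x)v_j(y)$ is a superposition of propagators of the equation
\[
J\partial_t^2\phi=h^2\Div(A\nabla\phi)-J\phi
\]
over times $|t|\le R$, and the speed of propagation is less than $2h$. This has two consequences.
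\begin{enumerate}
\item[(F1)] The restriction of the kernel to $T_r\times T_r$ depends only on the values of $c$ on $T_{r+2Rh}$.
\item[(F2)] If $c=c_s$ and $d(x)\ge4Rh$, then near $(x,x)$ the kernel is the pull-back under $\Psi_s$ of the kernel of $\psi(\sqrt{1-h^2\Delta})$ on $\R^n$.
\end{enumerate}

\begin{lemma}\label{lem:density}
Let $u$ be smooth and admissible, and let $c=c_s$. For $\omega\ge1$, $R\ge1$ and $x\in B$,
\[
\sum_{j:\,|\omega_j-\omega|\le1/R}\varrho_j(x)\le Ch^{-n}\omega^{n+2}\min\Big(1,\frac1R+\frac h{d(x)}\Big).
\]
\end{lemma}

\begin{proof}
We may work in $\Omega=\Omega_{su}$. Let $v=e^{-tH_\Omega}f$, where $f$ is a finite linear combination of eigenfunctions. Following Bernstein's classical method, we note that $t|\nabla v|^2+v^2/2$ is a subsolution of the heat equation. Its outer normal derivative is non-positive by convexity. Indeed, $\partial_\nu v^2=0$ in both cases. In the Neumann case $\partial_\nu|\nabla v|^2=-2\,\mathrm{II}(\nabla v,\nabla v)$, where $\mathrm{II}\ge0$ is the second fundamental form. In the Dirichlet case $\Delta v=0$ on $\partial\Omega$, which gives $\partial_\nu|\nabla v|^2=-2(\operatorname{tr}\mathrm{II})(\partial_\nu v)^2$. By the maximum principle,
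\[
\sqrt t\,\|\nabla e^{-tH_\Omega}f\|_\infty\le\|f\|_\infty .
\]
The sets $\Omega$ are uniformly bi-Lipschitz images of $B$, so $\|e^{-tH_\Omega}\|_{L^2\to L^\infty}\le Ct^{-n/4}$ for $t\le1$ by Nash's inequality \cite[Section 2.4]{Dav}. Consequently, every $f$ spanned by eigenfunctions with eigenvalues at most $1/t$ satisfies $\|f\|_\infty+\sqrt t\|\nabla f\|_\infty\le Ct^{-n/4}\|f\|_2$. With $t=h^2/(\omega+1)^2$, duality gives
\[
\sum_{\omega_j\le\omega+1}\varrho_j(x)\le Ch^{-n}\omega^{n+2}.
\]

It remains to treat the case $R'=\min(R,d(x)/(4h))\ge1$. Choose $\phi\ge\1_{[-1,1]}$ band-limited of width $1$, and put $\psi(\tau)=\phi(R'(\tau-\omega))+\phi(R'(\tau+\omega))$. By (F2), the sum in the lemma is at most
\[
Ch^{-n}\int_{\R^n}(1+|\xi|^2)\,\psi\big(\sqrt{1+|\xi|^2}\big)\,d\xi\le Ch^{-n}\omega^{n+1}/R' .\qedhere
\]
\end{proof}

\subsection{Approximation of a large ball by a half-space}
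Let $p_t^\rho$ be the heat kernel of the ball of radius $\rho\ge1$, and $p_t^\infty$ that of the half-space. We differentiate it at most once in each variable, $m\le2$ times in total, and evaluate at two boundary points at geodesic distance $r$. Let $\mathcal D^\rho(t,r)$ be any component of the result, in frames parallel along the geodesic.

The boundaries of these domains are uniformly smooth. The Gaussian heat kernel bounds \cite[Chapter 3]{Dav} and the parabolic Schauder estimates therefore give
\begin{equation}\label{eq:Gauss}
|\mathcal D^\rho(t,r)|\le Ct^{-\frac{n+m}2}e^{t/2}e^{-r^2/(Ct)},\qquad t>0,\quad1\le\rho\le\infty .
\end{equation}
The same estimates show that, as $\rho\to\infty$, subsequences of the kernels converge locally with their derivatives. Every limit is a fundamental solution of the half-space problem with Gaussian bounds, and hence equals $p_t^\infty$. Thus $\mathcal D^\rho(1,\cdot)\to\mathcal D^\infty(1,\cdot)$ locally uniformly. By scaling,
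\[
\mathcal D^\rho(t,r)=t^{-\frac{n+m}2}\mathcal D^{\rho/\sqrt t}(1,r/\sqrt t).
\]
We use this identity for $t\le\rho$ and \eqref{eq:Gauss} for $t>\rho$. With a larger $C$, we obtain
\begin{equation}\label{eq:halfspace}
|\mathcal D^\rho(t,r)-\mathcal D^\infty(t,r)|\le o(1)\,t^{-\frac{n+m}2}e^{3t/4}e^{-r^2/(Ct)}\qquad\text{as }\rho\to\infty ,
\end{equation}
uniformly in $t>0$ and $0\le r\le\pi\rho$.

\begin{lemma}\label{lem:kernel}
For $1\le\rho\le\infty$ we have $|\K^\rho(r)|\le Cr^{-n}e^{-cr}$. As $\rho\to\infty$,
\[
|\K^\rho(r)-\K^\infty(r)|\le o(1)\,r^{-n}e^{-cr},
\]
uniformly in $0<r\le\pi\rho$.
\end{lemma}

\begin{proof}
By Leibniz's rule, $\K^\rho$ is a finite sum of products of two integrals $\int_0^\infty t^je^{-t}\mathcal D^\rho(t,r)\,dt$. The two exponents $j$ add up to at least $N-2$. The integral
\[
\int_0^\infty t^{j-\frac{n+m}2}e^{-t/4}e^{-r^2/(Ct)}\,dt
\]
is at most $Cr^{-n}e^{-cr}$ for every $j\ge0$, and at most $Ce^{-cr}$ if $j>n/2$. The latter applies to one of the two factors. Both claims now follow from \eqref{eq:Gauss} and \eqref{eq:halfspace}.
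\end{proof}

\section{Estimates for the variations in different parts of the domain}\label{sec:regions}

In the next two subsections, $g$ is band-limited of width $R$ and $u$ is smooth and admissible. We write
\[
z(s)=Z_{G,h}(\Omega_{su}),\qquad T=T_{4Rh},\qquad T'=T_{6Rh},
\]
and dots denote derivatives in $s$.

\subsection{The contribution of the bulk}

\begin{lemma}\label{lem:bulk}
For $s\in[0,1]$,
\begin{equation}\label{eq:zprime}
\dot z(s)=h^{n-1}\Phi'(c_s)[\1_T\dot c_s]-h^{-1}L_G\int_T\dot J_s .
\end{equation}
If $b$ is supported in $T$, then $\Phi^{(k)}(c)[b,b_2,\dots,b_k]=\Phi^{(k)}(c)[b,\1_{T'}b_2,\dots,\1_{T'}b_k]$.
\end{lemma}

\begin{proof}
The functions $g'(\omega)/\omega$ and $\omega g'(\omega)$ are band-limited of width $R$. By \eqref{eq:first} and (F1), $\Phi'(c)[b]$ depends only on $c|_{T'}$ when $b$ is supported in $T$. Differentiating in $c$ gives the second claim.

Let $X=\dot\Psi_s\circ\Psi_s^{-1}$, and regard the $v_j$ as functions on $\Omega_{su}$. By \eqref{eq:first}, $\Phi'(c_s)[\1_{B\setminus T}\dot c_s]$ is the integral over $\Psi_s(B\setminus T)$ of
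\[
\sum_j\frac{g'(\omega_j)}{2\omega_j}\Big(\big(h^2|\nabla v_j|^2+(1-\omega_j^2)v_j^2\big)\Div X-2h^2\nabla v_j\cdot DX\,\nabla v_j\Big).
\]
By (F2), this expression has the same value as on $\R^n$, namely
\[
-(2\pi h)^{-n}\int_{\R^n}2G'(|\xi|^2)\,\xi\cdot DX\,\xi\,d\xi=h^{-n}L_G\Div X .
\]
Its integral is $h^{-n}L_G\int_{B\setminus T}\dot J_s$. This cancels the corresponding part of the derivative of the volume term.
\end{proof}

\subsection{The contribution of the boundary layer}

\begin{proposition}\label{prop:derivatives}
For $s\in[0,1]$,
\[
|\ddot z(s)|\le C\langle g\rangle_R\,[u]_h^2,\qquad|\dddot z(s)|\le C_g\|u\|_\Lip\,[u]_h^2 ,
\]
where $C$ depends only on $n$, and $C_g$ only on $n$ and $g$.
\end{proposition}

\begin{proof}
\emph{The second derivative.} By Lemma \ref{lem:bulk},
\begin{equation}\label{eq:zsecond}
\ddot z=h^{n-1}\Big(\Phi'(c_s)[\1_T\ddot c_s]+\Phi''(c_s)[\1_T\dot c_s,\1_{T'}\dot c_s]\Big)-h^{-1}L_G\int_T\ddot J_s .
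\end{equation}
By \eqref{eq:cs} and Lemma \ref{lem:ext}, the last term is bounded by $C\langle g\rangle_R[u]_h^2$. Put
\[
\theta_j=\omega_j^6\sup_{|\tau-\omega_j|\le1/R}\big(R|g'(\tau)|+|g''(\tau)|\big).
\]
We claim that, for $i=0,1,2$, the divided difference of $x^iF'(x)$ at $x_j,x_k$ is at most $C(\theta_j+\theta_k)$ in absolute value. Recall that $F'(x)=-\omega^3g'(\omega)/2$. If $|\omega_j-\omega_k|\le1/R$, the claim follows from the mean value theorem. Otherwise it follows from $|x_j-x_k|\ge c\min(\omega_j,\omega_k)^{-3}/R$.

We insert this into \eqref{eq:second} and sum over one index by means of $\sum_k\alpha_{jk}^2=\|\alpha e_j\|^2$, the same identity for $\mu$, and \eqref{eq:alpha}. Together with \eqref{eq:first} and \eqref{eq:cs}, this bounds the bracket in \eqref{eq:zsecond} by the weighted trace
\[
C\sum_j\theta_j\int_{T'}w^2\varrho_j .
\]
Group the $\omega_j$ into intervals of length $1/R$. On $T'$ we have $1/R\le6h/d$. Lemma \ref{lem:density} and \eqref{eq:Bernstein} therefore bound the weighted trace by
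\[
Ch^{-n}R^3\int_\R(1+|\omega|)^M|g|\,d\omega\ \int_{T'}w^2\min(1,h/d)\,dx .
\]
Split $T'$ into $T_h$ and at most $C\log(2R)$ dyadic shells. By Lemma \ref{lem:ext}, each of these regions contributes at most $Ch[u]_h^2$ to the last integral. This proves the first estimate.

\emph{The third derivative.} We first show that, at $c=c_s$,
\begin{equation}\label{eq:multi}
\begin{gathered}
|\Phi'[b]|\le C_gh^{-n}\|b\|_1,\qquad|\Phi''[b_1,b_2]|\le C_gh^{-n}\|b_1\|_2\|b_2\|_2,\\
|\Phi'''[b_1,b_2,b_3]|\le C_gh^{-n}\|f\|_\infty\|f\|_2^2\qquad\text{if }|b_1|,|b_2|,|b_3|\le f .
\end{gathered}
\end{equation}
The first bound follows from \eqref{eq:first} and Lemma \ref{lem:density}. For the others, differentiate \eqref{eq:Duhamel} $k$ times, $k=2,3$, with $N=6n+3$. The result is a superposition, of total mass at most $C_g$, of traces of products. Each product contains one factor $\alpha_i$ or $\mu_i$ for each $b_i$, some unitary functions of $K$, and at least $N-3$ factors $K$.

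In cyclic order, the factors $\alpha_i,\mu_i$ leave $k$ gaps, and one of these contains $K^{2n}$. This gap lies between factors that belong to two different $b_i$. By \eqref{eq:alpha} and Lemma \ref{lem:density},
\[
\|\alpha_iK^n\|_{\mathfrak S_2}^2+\|\mu_iK^n\|_{\mathfrak S_2}^2\le C\int_B|b_i|^2\sum_j\omega_j^{-4n}\varrho_j\le Ch^{-n}\|b_i\|_2^2 .
\]
Estimating all remaining factors in the operator norm gives \eqref{eq:multi}.

Now differentiate \eqref{eq:zprime} twice. By Lemma \ref{lem:bulk}, all arguments may be restricted to $T'$. Then \eqref{eq:cs} and \eqref{eq:multi} give $|\dddot z|\le C_gh^{-1}\|w\|_\infty\int_{T'}w^2$, and Lemma \ref{lem:ext} completes the proof.
\end{proof}

For band-limited $G$, the functional $u\mapsto Z_{G,h}(\Omega_u)$ is smooth near $0$ in the Lipschitz norm and invariant under $O(n)$. Its first derivative at $0$ is therefore $\kappa\int_\Sph u$ for some number $\kappa$, and its second derivative is diagonal in spherical harmonics. In view of \eqref{eq:constraint}, the second variation at fixed volume is
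\[
Q_{G,h}(u)=\frac{d^2}{ds^2}Z_{G,h}(\Omega_{su})\Big|_{s=0}+(n+1)\kappa\|u\|^2=\sum_{\ell\ge0}q_{G,h}(\ell)\|u_\ell\|^2 .
\]
Translating $B$ changes neither the volume nor $Z_{G,h}$, so $q_{G,h}(1)=0$. Together with Proposition \ref{prop:derivatives}, this gives $|\kappa|\le C\langle g\rangle_R$.

Now let $G\in\F$ be arbitrary. For smooth $u$ and small $|s|$, the series for $Z_{G,h}(\Omega_{su})$ converges uniformly together with two derivatives in $s$. Hence $Q_{G,h}$ is given by the same formula. It is linear in $G$, and
\begin{equation}\label{eq:qbound}
q_{G,h}(1)=0,\qquad|q_{G,h}(\ell)|\le C\|G\|_\F\,m_h(\ell).
\end{equation}

\begin{proposition}\label{prop:local}
Let $u$ be admissible and normalized.
\begin{enumerate}
\item[(a)] For all $G\in\F$ we have $|Z_{G,h}(\Omega_u)-Z_{G,h}(B)|\le C\|G\|_\F[u]_h^2$.
\item[(b)] For $G\in\F$ and $c_0>0$ there is $\varepsilon=\varepsilon(n,G,c_0)>0$ with the following property. If $\varsigma q_{G,h}(\ell)\ge c_0m_h(\ell)$ for all $\ell\ge2$, and if $\|\tilde G-G\|_\F\le\varepsilon$ and $\|u\|_\Lip\le\varepsilon$, then
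\[
\varsigma\big(Z_{\tilde G,h}(\Omega_u)-Z_{\tilde G,h}(B)\big)\ge\frac{c_0}4[u]_h^2 .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $g$ be band-limited. For smooth admissible $u$, Taylor's formula and Proposition \ref{prop:derivatives} give
\begin{align*}
\Big|z(1)-z(0)-\kappa\int_\Sph u\Big|&\le C\langle g\rangle_R[u]_h^2,\\
\Big|z(1)-z(0)-\kappa\int_\Sph u-\tfrac12\ddot z(0)\Big|&\le C_g\|u\|_\Lip[u]_h^2 .
\end{align*}
A general admissible $u$ is the limit, uniformly and in $H^1(\Sph)$, of smooth averages of its rotations. Eigenvalues are continuous under Hausdorff convergence of convex sets \cite[Section 2.3]{Hen}, so both bounds persist. The first bound and \eqref{eq:constraint} prove (a) for band-limited functions, and hence on $\F$ by summation.

For (b), choose a band-limited $G_1$ with $\|G-G_1\|_\F\le\delta$. We apply (a) to $\tilde G-G_1$, the second bound and \eqref{eq:constraint} to $G_1$, and \eqref{eq:qbound} to $G-G_1$. This gives
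\[
\Big|Z_{\tilde G,h}(\Omega_u)-Z_{\tilde G,h}(B)-\tfrac12Q_{G,h}(u)\Big|\le\big(C\delta+C\varepsilon+C_{G_1}\varepsilon\big)[u]_h^2 .
\]
By \eqref{eq:constraint}, the degrees $0$ and $1$ contribute at most $C\varepsilon^2[u]_h^2$ to $[u]_h^2$. Hence $\varsigma Q_{G,h}(u)\ge(c_0-C_{G,c_0}\varepsilon^2)[u]_h^2$. Choose first $\delta$ and then $\varepsilon$ small.
\end{proof}

\subsection{The second variation at the ball}

\begin{lemma}\label{lem:exact}
For $G(E)=(1+E)^{-N}$ with $N\ge N_0$,
\begin{equation}\label{eq:exact}
h^2q_{G,h}(\ell)=-|\Sph^{n-2}|\int_0^{\pi/h}\K^{1/h}(r)\,(P_1-P_\ell)(\cos hr)\Big(\frac{\sin hr}h\Big)^{n-2}dr .
\end{equation}
\end{lemma}

\begin{proof}
Let $u,\tilde u\in C^\infty(\Sph)$ have disjoint supports. The trace depends only on the domain, so we may use smooth extensions $U,\tilde U$ with disjoint supports. The mixed derivative of $Z_{G,h}(\Omega_{su+t\tilde u})$ at $0$ is then $h^{n-1}\Phi''(c_0)[b,\tilde b]$, where $c_0=(I,1)$ and $b,\tilde b$ are the first variations of the coefficients.

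We use \eqref{eq:logdet} and dilate the ball by $1/h$. Then $\Pi^{-1}$ corresponds to $\G_a$, and $\beta$ to the form
\[
\beta(v,v')=\int\Big((\nabla v\cdot\nabla v'+avv')\Div X-\nabla v\cdot(DX+DX^T)\nabla v'\Big),
\]
where $X=-h^{-1}u\,\nu$ on the boundary. Suppose that $v$ and $v'$ solve $(-\Delta+a)v=0$ near the support of $X$. Then the integrand is the divergence of
\[
X(\nabla v\cdot\nabla v'+avv')-(X\cdot\nabla v)\nabla v'-(X\cdot\nabla v')\nabla v ,
\]
and we obtain the Rellich identity
\[
\beta(v,v')=-h^{-1}\int_{\partial}u\,\big(\nabla v\cdot\nabla v'+avv'-2\,\partial_\nu v\,\partial_\nu v'\big),
\]
the integral being over the dilated sphere. The Green function is smooth on the product of the two supports. Thus $\Tr(\Pi^{-1}\beta\,\Pi^{-1}\tilde\beta)$ is obtained by applying $\beta$ in $x$ and $\tilde\beta$ in $y$ to the pair $(\G_a,\G_a)$. By the Rellich identity and the boundary conditions, the result is $h^{-2}\iint\K_a(x,y)u(x)\tilde u(y)$, with $\K_a$ as in \eqref{eq:K}.

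It follows that the bilinear form of $Q_{G,h}$ agrees, on pairs with disjoint supports, with
\[
-\frac{h^{n-3}}2\iint\K^{1/h}\,\big(u(x)-u(y)\big)\big(\tilde u(x)-\tilde u(y)\big).
\]
The difference of the two forms has its kernel on the diagonal and is $O(n)$-invariant. It is therefore given by a polynomial in $\Delta_\Sph$. For fixed $h$, the eigenvalues of both forms are $O(\ell)$, by \eqref{eq:qbound} and Lemma \ref{lem:kernel}. So this polynomial is a constant. By the Funk--Hecke formula, \eqref{eq:exact} holds with $1$ in place of $P_1$, up to an additive constant. This constant is determined by $q_{G,h}(1)=0$.
\end{proof}

Put $\zeta_\ell=(\ell-1)(\ell+n-1)/\ell^2$. For $\ell\ge2$ we have $3/4\le\zeta_\ell\le n$.

\begin{proposition}\label{prop:asymp}
For every $G\in\F$,
\[
\lim_{h\to0}\ \sup_{\ell\ge2}\ \frac{\big|q_{G,h}(\ell)-\varsigma\,\zeta_\ell\,h^{-2}\sigma_G(h\ell)\big|}{m_h(\ell)}=0 .
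\]
In particular, if $G$ is non-increasing and not identically zero, then there is $c_0>0$ such that $\varsigma q_{G,h}(\ell)\ge c_0m_h(\ell)$ for all $\ell\ge2$ and all small $h$.
\end{proposition}

\begin{proof}
Write $\tau=h\ell$, so that $h^2m_h(\ell)$ is comparable to $\min(\tau^2,\tau)$. The last statement follows from the first and Lemma \ref{lem:symbol}. By Lemma \ref{lem:class}(d), Lemma \ref{lem:symbol} and \eqref{eq:qbound}, it suffices to prove the first statement for $G=(1+E)^{-N}$.

Let $\mathsf j(t)$ be the average of $\cos(t\theta_1)$ over $\theta\in\Sph^{n-2}$. Lemma \ref{lem:flat} reads
\[
\varsigma\sigma_G(\tau)=-|\Sph^{n-2}|\int_0^\infty\K^\infty(r)\big(1-\mathsf j(\tau r)\big)r^{n-2}\,dr .
\]
The function $P_\ell(\cos\vartheta)$ is an even trigonometric polynomial of degree $\ell$ bounded by $1$. Bernstein's inequality therefore gives
\begin{equation}\label{eq:Pl}
P_\ell(\cos\vartheta)=1-\frac{\ell(\ell+n-2)}{2(n-1)}\vartheta^2+O(\ell^4\vartheta^4),\qquad|(P_1-P_\ell)(\cos\vartheta)|\le C\min(1,\ell^2\vartheta^2).
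\end{equation}
Note also that $\int_0^\infty r^{-2}e^{-cr}\min(1,\tau^2r^2)\,dr\le C\min(\tau^2,\tau)$. By Lemma \ref{lem:kernel}, we may thus replace $\K^{1/h}$ by $\K^\infty$, the last factor by $r^{n-2}$, and the upper limit by $\infty$ in \eqref{eq:exact}. The error is $o(\min(\tau^2,\tau))$, uniformly in $\ell$.

It remains to show that, along any sequence of pairs $(h,\ell)$ with $h\to0$,
\[
\int_0^\infty r^{-2}e^{-cr}\big|(P_1-P_\ell)(\cos hr)-\zeta_\ell\big(1-\mathsf j(\tau r)\big)\big|\,dr=o\big(\min(\tau^2,\tau)\big).
\]
Passing to a subsequence, we have one of two cases. If $\tau\to0$, then by \eqref{eq:Pl} the quadratic terms cancel and the integral is $O(\tau^4)$. If $\tau$ is bounded below, then $\ell\to\infty$ and $\zeta_\ell\to1$. Substitute $t=\tau r$. By the Mehler--Heine formula \cite[Theorem 8.1.1]{Sze}, $P_\ell(\cos(t/\ell))\to\mathsf j(t)$. Dominated convergence, with the majorant $C\min(1,t^{-2})$, shows that the integral is $o(\tau)$.
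\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\subsection{Large energies}
We use the following case $\gamma=1$ of results of Frank and Larson.

\begin{theorem}[{\cite[Theorem 1.1]{FL25} and \cite[Theorem 1.7]{FLconvex}}]\label{thm:FL}
For convex $\Omega$ with $|\Omega|=|B|$ put
\[
\mathcal E(\Omega,\lambda)=\varsigma\big(R_1(\Omega,\lambda)-L_{(1-E)_+}|B|\lambda^{1+n/2}\big).
\]
Then $\lambda^{-(n+1)/2}\mathcal E(B,\lambda)$ and $\lambda^{-(n+1)/2}\inf_\Omega\mathcal E(\Omega,\lambda)$ have the same finite limit $e_0$ as $\lambda\to\infty$. If $\lambda_k\to\infty$ and $\lambda_k^{-(n+1)/2}\mathcal E(\Omega_k,\lambda_k)\to e_0$, then, up to translations, $\Omega_k\to B$ in the Hausdorff distance.
\end{theorem}

\begin{proposition}\label{prop:global}
Let $G\in\F$ be convex and not identically zero. There are $c,\varepsilon>0$ such that
\[
\varsigma\big(Z_{\tilde G,h}(\Omega)-Z_{\tilde G,h}(B)\big)\ge c\,\A(\Omega)^2
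\]
for all $h\le\varepsilon$, all convex functions $\tilde G$ with $\|\tilde G-G\|_\F\le\varepsilon$, and all convex sets $\Omega$ with $|\Omega|=|B|$.
\end{proposition}

\begin{proof}
Otherwise there are $h_k\to0$, convex $G_k\to G$ and sets $\Omega_k$ such that
\begin{equation}\label{eq:contra}
\varsigma\big(Z_{G_k,h_k}(\Omega_k)-Z_{G_k,h_k}(B)\big)<k^{-1}\A(\Omega_k)^2 .
\end{equation}
Since $G_k(E)=\int_0^\infty(y-E)_+G_k''(y)\,dy$, we have
\[
\varsigma Z_{G_k,h_k}(\Omega)=\int_0^\infty h_k^{n+1}\mathcal E(\Omega,y/h_k^2)\,G_k''(y)\,dy .
\]
The integrand is non-negative by the Berezin--Li--Yau and Kr\"oger inequalities. For the ball, $\mathcal E(B,\lambda)\le C(\lambda+\lambda^{(n+1)/2})$. By Lemma \ref{lem:class}(a) and dominated convergence,
\[
\varsigma Z_{G_k,h_k}(B)\to e_0\int_0^\infty y^{(n+1)/2}G''(y)\,dy .
\]
Suppose that no subsequence of translates of $\Omega_k$ converges to $B$. Then Theorem \ref{thm:FL} gives $\liminf h_k^{n+1}\mathcal E(\Omega_k,y/h_k^2)>e_0y^{(n+1)/2}$ for every $y>0$. By Fatou's lemma, the left side of \eqref{eq:contra} has a positive lower limit. This is impossible, since $\A\le2$.

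So, along a subsequence, Lemma \ref{lem:graph} lets us assume that $\Omega_k=\Omega_{u^k}$ with $u^k$ normalized and $\|u^k\|_\Lip\to0$. A convex function in $\F$ is non-increasing. By Propositions \ref{prop:asymp} and \ref{prop:local}(b), the left side of \eqref{eq:contra} is at least $\frac{c_0}4[u^k]_{h_k}^2\ge c\A(\Omega_k)^2$ for large $k$. This contradicts \eqref{eq:contra}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:heat}]
By scaling we may assume $|\Omega|=|B|$. Apply Proposition \ref{prop:global} with $\tilde G=G=(1-E)_+^\gamma$ and $h=\lambda^{-1/2}$ for the theorem, and with $\tilde G=G=e^{-E}$ and $h=\sqrt t$ for the corollary. Both functions lie in $\F$ by Lemma \ref{lem:class}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:sharp}]
Let $\mathsf Y$ be the angular part of a non-radial eigenfunction for $\lambda$, and let $f$ be $\mathsf Y^2$ minus its mean.  Then $f\ne0$. Let $\Omega^s$ be the set $\{r\theta:0\le r<1+sf(\theta)\}$, dilated by a factor $1+O(s^2)$ so that $|\Omega^s|=|B|$. It is convex for small $s$.

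The eigenvalues of $\Omega^s$ form analytic branches. By Hadamard's formula \cite[Section 2.5]{Hen}, the slopes at $s=0$ of the branches issuing from an eigenspace of $B$ are the eigenvalues of the form $-\int_\Sph f\,(\partial_\nu v)^2$ on that space. The trace of this form is a multiple of $\int_\Sph f=0$. So the eigenvalues of $B$ below $\lambda$ change the Riesz mean by $O(s^2)$.

On the eigenspace of $\lambda$, the form takes a negative value, because $\int f\,\mathsf Y^2=\int f^2>0$. Hence one branch lies below $\lambda-cs$ for small $s>0$. Altogether,
\[
R_\gamma^\Dir(\Omega^s,\lambda)-R_\gamma^\Dir(B,\lambda)\ge(cs)^\gamma-Cs^2,
\]
which is positive for small $s>0$.
\end{proof}

\subsection{All energies}
From now on we consider only Dirichlet conditions. We need two facts about the heat trace at a fixed time.

\begin{lemma}\label{lem:heatHess}
Let $t>0$ and $G(E)=e^{-tE}$. There is $c>0$ such that $q_{G,1}(\ell)\le-c\ell$ for all $\ell\ge2$.
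\end{lemma}

\begin{proof}
Let $k_s(\vartheta)\ge0$ be the value of $\partial_{\nu_x}\partial_{\nu_y}p_s^1$ at points of $\Sph$ at distance $\vartheta$. For $B$ we have $\K_a=\int_0^\infty e^{-as}\mathsf k_s\,ds$, where $\mathsf k_s=\int_0^sk_{s'}k_{s-s'}\,ds'$. Let $G_N(E)=(1+E/a)^{-N}$ with $a=N/t$. Rescaling \eqref{eq:exact} with $h^2=1/a$ gives
\[
-q_{G_N,1}(\ell)=\int_0^\infty\frac{a^Ns^{N-1}e^{-as}}{(N-1)!}\,s\,I_s(\ell)\,ds,\qquad I_s(\ell)=\int_\Sph\mathsf k_s\,(P_1-P_\ell).
\]
As $N\to\infty$, $G_N\to G$ in $\F$, and the probability density in this formula concentrates at $s=t$. It therefore suffices to show that $I_s(\ell)\ge0$ for all $s$, and that $I_s(\ell)\ge c\ell$ for $s\in[t/2,2t]$.

Let $y\mapsto\bar y$ be the reflection in a hyperplane through $0$. For $x,y$ on the same side, $p^1_s(x,y)-p^1_s(x,\bar y)$ is the heat kernel of a half-ball, and hence non-negative. Thus $k_s$ is non-increasing in $\vartheta$. It is not constant, since its expansion contains $P_1$ with a positive coefficient. The differential equation for $P_\ell$ gives
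\[
\int_0^\vartheta(P_1-P_\ell)(\cos\varphi)\sin^{n-2}\varphi\,d\varphi=\frac{\sin^{n-1}\vartheta}{n-1}\Big(1-\frac{P_\ell'(\cos\vartheta)}{P_\ell'(1)}\Big),
\]
which is positive for $0<\vartheta<\pi$ and $\ell\ge2$. An integration by parts shows that $\int_\Sph k_{s'}k_{s-s'}(P_1-P_\ell)>0$. Hence $I_s(\ell)>0$, with a lower bound that is uniform on $[t/2,2t]$ for each fixed $\ell$.

For large $\ell$ we look at small angles. By \eqref{eq:halfspace} and scaling, $k_{s'}(\vartheta)\ge c\vartheta^{-n-2}$ when $\vartheta$ is small and $\vartheta^2\le s'\le2\vartheta^2$. Together with \eqref{eq:Gauss}, this shows that $\mathsf k_s(\vartheta)$ is comparable to $\vartheta^{-n}$ for small $\vartheta$, uniformly in $s\in[t/2,2t]$. So $\int_\Sph\mathsf k_s(1-P_1)\le C$, while \eqref{eq:Pl} gives
\[
\int_\Sph\mathsf k_s(1-P_\ell)\ge c\int_0^{c/\ell}\vartheta^{-n}(\ell\vartheta)^2\vartheta^{n-2}\,d\vartheta\ge c\ell .\qedhere
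\]
\end{proof}

The second fact is the case of equality in \eqref{eq:Lut}. We include the polarization argument, which follows Burchard and Schmuckenschl\"ager \cite{BS}.

\begin{lemma}\label{lem:equality}
If $\Omega$ is convex and equality holds in \eqref{eq:Lut} for some $t>0$, then $\Omega$ is a ball.
\end{lemma}

\begin{proof}
Let $\Sigma$ be a hyperplane that bisects the volume of $\Omega$. Fold $\Omega$ along $\Sigma$, obtaining two convex subsets $O_1,O_2$ of one closed half-space. The polarization of $\Omega$ is the open set of the same volume whose folded halves are $O_1\cup O_2$ and $O_1\cap O_2$.

The heat trace is the measure of the Brownian loops of duration $t$ that stay in the set. Given the folded loop, its excursions $e$ from $\Sigma$ lie on either side independently with probability $1/2$; a loop that misses $\Sigma$ counts as one excursion. For each $e$,
\[
\1_{e\subset O_1}+\1_{e\subset O_2}\le\1_{e\subset O_1\cup O_2}+\1_{e\subset O_1\cap O_2}.
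\]
So polarization does not decrease the trace. If $O_1\ne O_2$, then neither set contains the other, as their volumes agree. The interior of $O_1\cup O_2$ is connected, so a set of loops of positive measure stays in it without staying in $O_1$ or in $O_2$. Then the trace increases strictly, contradicting \eqref{eq:Lut} for the polarized set. Hence $\Omega$ has a hyperplane of symmetry in every direction and is a ball.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:all}]
Let $|\Omega|=|B|$ and $E_1=\lambda_1(B)$. For $\lambda\le E_1$ both sides vanish by the Faber--Krahn inequality. So, if the theorem fails, there are $\gamma^k\to\infty$, $\lambda^k>E_1$ and convex sets $\Omega_k$ of volume $|B|$, none of them a ball, such that
\begin{equation}\label{eq:beats}
R_{\gamma^k}(\Omega_k,\lambda^k)\ge R_{\gamma^k}(B,\lambda^k).
\end{equation}
We may assume that $t_k=\gamma^k/\lambda^k\to t\in[0,\infty]$.

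We use three standard facts, see \cite{FLW,Hen}. First, $\lambda_j(\Omega_k)\ge cj^{2/n}$. Second, $\lambda_2(\Omega_k)\ge2^{2/n}E_1$. Third, if $\lambda_1(\Omega_k)$ is bounded, then the inradii are bounded below, so a subsequence of translates converges to a convex set, and the eigenvalues converge as well.

\emph{Case $t=0$.} By Lemma \ref{lem:class}(b), the convex functions $(1-E/\gamma^k)_+^{\gamma^k}$ converge to $e^{-E}$ in $\F$. Proposition \ref{prop:global} with $h=\sqrt{t_k}$ contradicts \eqref{eq:beats}.

\emph{Case $0<t<\infty$.} The functions $G_k(E)=(1-E/\lambda^k)_+^{\gamma^k}$ are bounded by $e^{-t_kE}$ and converge to $e^{-tE}$ in $\F$. By \eqref{eq:beats}, $\liminf\Tr e^{-t_kH_{\Omega_k}}\ge\Tr e^{-tH_B}$. Hence $\lambda_1(\Omega_k)$ is bounded, and every limit of translates of $\Omega_k$ gives equality in \eqref{eq:Lut}. By Lemmas \ref{lem:equality} and \ref{lem:graph}, we may assume $\Omega_k=\Omega_{u^k}$ with $u^k\neq0$ normalized and $\|u^k\|_\Lip\to0$. Lemma \ref{lem:heatHess} and Proposition \ref{prop:local}(b) with $h=1$ contradict \eqref{eq:beats}.

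\emph{Case $t=\infty$.} Put
\[
\tau_k=\frac{\gamma^k}{\lambda^k-E_1}\to\infty,\qquad\Theta_k(E)=\Big(\frac{(\lambda^k-E)_+}{\lambda^k-E_1}\Big)^{\gamma^k}.
\]
For $E\ge E_1$ and large $k$ we have $\Theta_k(E)\le e^{-\tau_k(E-E_1)}$, and $|\Theta_k^{(i)}(E)|\le\tau_k^ie^{-\tau_k(E-E_1)/2}$ for $i\le4$. Choose a smooth function $\chi_0$ that vanishes near $[0,E_1]$ and equals $1$ near $[2^{2/n}E_1,\infty)$. Then $\|\chi_0\Theta_k\|_\F\to0$ and $\sum_{j\ge2}\Theta_k(\lambda_j(\Omega_k))\to0$.

Thus \eqref{eq:beats} forces $\delta_k=\tau_k(\lambda_1(\Omega_k)-E_1)\to0$. By the equality case of the Faber--Krahn inequality, we may again assume $\Omega_k=\Omega_{u^k}$ with $u^k\ne0$ normalized and $\|u^k\|_\Lip\to0$.

The second variation of $\lambda_1$ at $B$, at fixed volume, is coercive in $H^{1/2}(\Sph)$ on the harmonics of degree $\ell\ge2$; this is classical, see \cite{DL}. Near $B$, the trace of $G(E)=-E(1-\chi_0(E))$ equals $-\lambda_1$. So Proposition \ref{prop:local}(b) with $h=1$ gives $\lambda_1(\Omega_k)-E_1\ge c[u^k]_1^2$. We apply Proposition \ref{prop:local}(a) to $\chi_0\Theta_k$ and conclude from \eqref{eq:beats} that
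\[
0\le\Tr\Theta_k(H_{\Omega_k})-\Tr\Theta_k(H_B)\le e^{-\delta_k}-1+o(1)[u^k]_1^2\le\Big(-\frac{c\,\tau_k}2+o(1)\Big)[u^k]_1^2 .
\]
The right side is negative for large $k$. This contradiction completes the proof.
\end{proof}

\end{document}
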